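\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[headings]{fullpage}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{propn}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{discussion}[equation]{Discussion}
\newtheorem{notation}[equation]{Notation}

\DeclareMathOperator{\ara}{ara}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\hdepth}{hdepth}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Ver}{Vert}
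\DeclareMathOperator{\charact}{char}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\minus}{\smallsetminus}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Arithmetic rank and homotopical depth]{Arithmetic rank of monomial ideals, homotopical depth and undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the arithmetic rank of every monomial ideal whose height exceeds its dimension by at least four, over an algebraically closed field of characteristic zero. It is the number of variables minus the homotopical depth of the associated simplicial complex. In this range a Stanley--Reisner ideal is a set-theoretic complete intersection if and only if its complex is homotopy Cohen--Macaulay, and the condition is sufficient in every characteristic.

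It follows that arithmetic rank is not computable. No algorithm decides whether a union of three-dimensional coordinate subspaces of $\CC^n$ is a set-theoretic complete intersection.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Bbbk$ be an algebraically closed field, $R=\Bbbk[x_1,\dots,x_n]$, and $I$ an ideal of $R$ with zero set $X\subseteq\Aff^n$. The \emph{arithmetic rank} $\ara I=\ara X$ is the smallest number of polynomials whose common zero set is $X$. If it equals $\height I$, then $X$ is a \emph{set-theoretic complete intersection}. Cohomology gives lower bounds for this number, but it does not produce equations, and the exact value has been unknown in general even for monomial ideals. We may pass to the radical, so a monomial ideal will be the Stanley--Reisner ideal $I_\Delta$ of a simplicial complex $\Delta$. Its zero set $X_\Delta$ is the union of the coordinate subspaces indexed by the faces of $\Delta$.

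The basic estimate, due to Lyubeznik~\cite{Lyu84}, is
\begin{equation}\label{eq:pd}
\ara I_\Delta\ge \pd R/I_\Delta .
\end{equation}
Yan~\cite{Yan00} used \'etale cohomology to show that it is strict for the six-vertex real projective plane when $\charact\Bbbk\ne2$. Kummini and Walther~\cite{KW10} expressed the top degree of the mod $\ell$ cohomology of $\Aff^n\minus X_\Delta$ through Betti numbers in characteristic $\ell$. Thus free resolutions over other fields also constrain the arithmetic rank. See~\cite{TV26} for recent work on the cohomological dimensions of arrangements.

In the other direction, there are the lemma of Schmitt and Vogel~\cite{SV79}, Kimura's bound by the length of a Lyubeznik resolution~\cite{Kim09a}, and its extension to rooting complexes in~\cite{KW10}. Equality in~\eqref{eq:pd} has been proved for various families, among them Cohen--Macaulay ideals of height two~\cite{Kim09b} and polygons~\cite{BT09}, and it persists when a cone is erected over a face~\cite{BT08}. Behind all this work lies the following problem; compare~\cite{Bar08}.

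\begin{question}\label{q:main}
Which invariant of $\Delta$ is $\ara I_\Delta$? In particular, which Cohen--Macaulay complexes give set-theoretic complete intersections?
\end{question}

For each value of $d=\dim R/I_\Delta$, we answer this for all but finitely many ideals. Corollary~\ref{cor:formula} states that
\begin{equation}\label{eq:main}
\ara I_\Delta=n-\hdepth\Delta\qquad\text{if }\charact\Bbbk=0\text{ and }n\ge 2d+4 .
\end{equation}
Here $\hdepth\Delta$ is the homotopical depth of Definition~\ref{defn:hdepth}. An equivalent form is
\begin{equation}\label{eq:main2}
\ara I_\Delta=\max\bigl(\{\pd \FF[\Delta]:\FF\text{ a field}\}\cup\{n-|\sigma|-2:\lk_\Delta\sigma\text{ is not simply connected}\}\bigr),
\end{equation}
where $\FF[\Delta]$ is the Stanley--Reisner ring, viewed as a module over $\FF[x_1,\dots,x_n]$. So once~\eqref{eq:pd} is taken in all characteristics, fundamental groups are the only further obstruction. The inequality $\ge$ in~\eqref{eq:main} follows quickly from a theorem of Hamm. The substance of the paper is the inequality $\le$, which holds in every characteristic (Theorem~\ref{thm:main}). For instance, in this range all shellable complexes and all piecewise linear spheres give set-theoretic complete intersections.

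Since triviality of a finitely presented group is undecidable, \eqref{eq:main} implies that there is no algorithm for arithmetic rank, even for monomial ideals of dimension three. It also implies that the degrees of the equations admit no computable bound (Theorem~\ref{thm:undecidable}). In particular, no computable invariant of the lcm-lattice, such as those studied in~\cite{KW10}, can equal the arithmetic rank in general.

\medskip

To prove the upper bound we must turn a null-homotopy of arbitrary complexity into equations, without adding variables. Section~\ref{sec:algebra} shows that a component can be added to a set-theoretic complete intersection, or removed from one, provided that the locus along which it is attached sweeps out a cylinder in the other components. Section~\ref{sec:moves} shows that the corresponding combinatorial moves connect every homotopy Cohen--Macaulay complex to a simplex. The intermediate complexes may have a very large number of vertices, but they all have the same dimension, so they can be realized in one affine space. This is done in Section~\ref{sec:formula}. The equations we obtain are in general not homogeneous, and the case of small height remains open.

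\begin{defn}\label{defn:hdepth}
Simplicial complexes are finite and contain the empty face. A space is $(-1)$-connected if it is nonempty, and every space is $j$-connected for $j\le-2$. The \emph{homotopical depth} $\hdepth\Delta$ is the largest integer $k$ such that the link $\lk_\Delta\sigma$ is $(k-|\sigma|-2)$-connected for every $\sigma\in\Delta$, including $\sigma=\varnothing$. It is at most the cardinality of any facet. The complex is \emph{homotopy Cohen--Macaulay}, in the sense of Quillen~\cite{Qui78}, if $\hdepth\Delta=\dim\Delta+1$.
\end{defn}

Homotopy Cohen--Macaulay complexes are pure, and their links are homotopy Cohen--Macaulay. If $\hdepth\Delta\ge k$, then the faces of cardinality at most $k$ form a homotopy Cohen--Macaulay complex of dimension $k-1$.

\section{Adding and removing components}\label{sec:algebra}

We prove two results on changing an algebraic set without increasing the number of its equations. Neither is specific to monomial ideals.

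\begin{notation}
In this section $\Bbbk$ has arbitrary characteristic, $k\ge1$ is an integer, and $c=n-k$. We write $V(-)$ for zero sets in $\Aff^n$. For a closed set $Y$, we write $I(Y)$ for its radical ideal and $\calO(Y)$ for its coordinate ring.
\end{notation}

\subsection*{Adding a linear space}
The determinant in the next proof is adapted from Barile and Terai~\cite{BT08}.

\begin{propn}\label{prop:add}
Let $X\subseteq\Aff^n$ be closed with $\ara X\le c$. Let $\Sigma$ be a linear subspace with $k+1\le\dim\Sigma\le c-2$, such that $X\cap\Sigma=V(g)\cap\Sigma$ for some $g\in R$. Then
\[
\ara\bigl(X\cup(\Sigma\cap V(s))\bigr)\le c\qquad\text{for every }s\in R .
\]
\end{propn}

\begin{proof}
Let $X=V(h_1,\dots,h_c)$. The morphism $\Sigma\minus V(g)\to\PP^{c-1}$ given by the $h_j$ is not surjective. After a linear change of the $h_j$, the zero set of $h_1,\dots,h_{c-1}$ on $\Sigma$ is therefore $V(g)\cap\Sigma$. For large $N$ we can then choose $b_j\in R$ such that
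\[
y=h_c^N+\sum_{j<c}b_jh_j
\]
agrees with $g^N$ on $\Sigma$. Each $h_j$ vanishes on $\Sigma\cap V(y)$, so some power of $h_j$ is congruent modulo $y$ to an element $f_j\in I(\Sigma)$. We have $X=V(y,f_1,\dots,f_{c-1})$.

Let $q=(q_1,\dots,q_{c-1})$ be a column of generators of $I(\Sigma)$, and write $(f_j^2)_{j<c}=Aq$ for a square matrix $A$ with entries in $I(\Sigma)$. Put
\[
F_j=f_j^2+yq_j\quad(j<c),\qquad D=\det(A+y\cdot\mathrm{Id}),\qquad G=(1+s)D-y^{c-1}.
\]
On $\Sigma$ the $F_j$ vanish and $G=sy^{c-1}$. At a common zero of the $F_j$ outside $\Sigma$, the nonzero vector $q$ lies in the kernel of $A+y\cdot\mathrm{Id}$, so $D=0$ and $G=-y^{c-1}$. Since $V(y,F_1,\dots,F_{c-1})=X$, it follows that $V(F_1,\dots,F_{c-1},G)=X\cup(\Sigma\cap V(s))$.
\end{proof}

\subsection*{Removing a component}

\begin{thm}\label{thm:remove}
Assume $n\ge2k+4$. Let $X,P\subseteq\Aff^n$ be closed, with $X$ of pure dimension $k$, and put $B=X\cap P$. Suppose that
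\begin{enumerate}
\item $B=P\cap V(t_0)$ for some $t_0\in I(X)$, and
\item for some vector $v$, the morphism $B\times\Aff^1\to\Aff^n$, $(p,\lambda)\mapsto p+\lambda v$, is finite and has image in $X$.
\end{enumerate}
If $\ara(X\cup P)\le c$, then $\ara X\le c$.
\end{thm}

Here is the plan. We first make $P\minus X$ smooth and sweep it out to a set $\Sigma$ of dimension $k+1$. Next we define $X\cup\Sigma$ by $c$ equations, of which $c-1$ cut out a scheme with only normal crossings along $\Sigma\minus X$. Finally we perturb these equations so that $\Sigma\minus X$ disappears. The last step rests on the fact that $\xi$ is a unit on the smoothing $\xi\eta=\varepsilon$ of a node, which also underlies the twisting of line bundles in the theory of limit linear series~\cite{EH86}.

\begin{discussion}\label{disc:facts}
We use the following facts.
\begin{enumerate}
\item\label{fact:glue} If $Y$ and $Z$ are closed and $g$ vanishes on $Y\cap Z$, then some element of $I(Y)$ agrees on $Z$ with a positive power of $g$. This is the Nullstellensatz.
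\item\label{fact:proj} Let $Y\subseteq\Aff^n\times\Aff^r$ be closed of dimension $e$, with $n\ge2e+1$. A general linear retraction onto $\Aff^n\times0$ is finite and injective on $Y$, and is an immersion at the smooth points of $Y$. Indeed, the secant, tangent and asymptotic directions of $Y$ lie in a subvariety of $\PP^{n+r-1}$ of dimension at most $2e$, and a general center of projection, of codimension $n$, misses it.
\item\label{fact:bass} A stably free module of rank greater than $e$ over a Noetherian ring of dimension $e$ is free~\cite{Bas64}.
\item\label{fact:bor} Boraty\'nski~\cite{Bor78} proved that a local complete intersection ideal $J\subseteq R$ of height $c$ with $J/J^2$ free over $R/J$ is generated up to radical by $c$ elements. Hence, if $X$ has pure codimension $c$ and is open and closed in $V(h_1,\dots,h_c)$, then $\ara X\le c$. For this, take for $J$ the factor of $(h_1,\dots,h_c)$ supported on $X$.
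\end{enumerate}
\end{discussion}

\begin{lemma}\label{lem:cylinder}
Assume the hypotheses of Theorem~\ref{thm:remove}, including $\ara(X\cup P)\le c$. Then either $\ara X\le c$, or there are closed sets $Q\subseteq\Sigma\subseteq\Aff^n$, polynomials $h_1,\dots,h_c,s\in R$, and $t\in I(X)$ with the following properties, where $Y^\circ$ denotes $Y\minus V(t)$.
\begin{enumerate}
\item $V(h_1,\dots,h_c)=X\cup Q$, and the differentials of the $h_j$ are independent along $Q^\circ$.
\item $\Sigma\cap V(t)=\Sigma\cap X$.
\item There is an isomorphism $Q^\circ\times\Aff^1\to\Sigma^\circ$ which is the inclusion on $Q^\circ\times0$, and $s$ generates the ideal of $Q^\circ$ in $\Sigma^\circ$.
\item The conormal module $\calN$ of $\Sigma^\circ$ in $\Aff^n$ is free of rank $c-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X\cup P=V(h)$ with $h\in R^c$. Choose $N$ so that $(t_0p)^N\in(h)$ for each $p$ in a finite generating set of $I(P)$. Put $h'=h+t_0^{N+1}g$, where $g\colon\Aff^n\to\Aff^c$ is a general affine-linear map, and let $Q$ be the closure of $V(h')\minus V(t_0)$. Since $V(h',t_0)=V(h,t_0)=X$, we have $V(h')=X\cup Q$. In $\calO(Q)$ the element $t_0$ is a nonzerodivisor and $(t_0p)^N\in(t_0^{N+1})$. Hence $p^N\in(t_0)$ there, and so
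\[
Q\cap V(t_0)\subseteq B .
\]
At a point with $t_0\ne0$, the $1$-jet of $h'$ takes all values as $g$ varies. That $h'$ vanishes there and its differential has rank less than $c$ is a condition of codimension $c+(k+1)>n$. So for general $g$ this happens at no such point. We replace $h$ by $h'$. If $Q$ is empty, then $\ara X\le c$. Otherwise $Q\minus V(t_0)$ is smooth of pure dimension $k$, with trivial normal bundle.

Let $Z=Q\times\Aff^1$, with coordinate $\lambda$ on the second factor, and regard $t_0$ as a function on $Z$ through the first factor. Let $\varphi(p,\lambda)=p+\lambda v$ and $J=\lambda t_0\calO(Z)$. The morphism $\varphi$ is finite on the zero set of $J$, which lies in $(Q\times0)\cup(B\times\Aff^1)$. Therefore $\calO(Z)$ is finite over its subring $\varphi^*R+J$. By the Artin--Tate lemma, this subring is generated over $\varphi^*R$ by finitely many elements $j_1,\dots,j_r\in J$, and we may take $j_1=\lambda t_0$. We obtain a finite morphism
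\[
\widetilde\psi=(\varphi,j_1,\dots,j_r)\colon Z\longrightarrow\Aff^n\times\Aff^r .
\]
It maps $\{t_0=0\}$ into $X\times0$, and it maps $Z^\circ=\{t_0\ne0\}$ into the complement of $X\times0$. On $Z^\circ$ it is an injective immersion. Where $\lambda\ne0$, this holds because the subring and $\calO(Z)$ agree after inverting $j_1$. Along $\lambda=0$, it holds because $j_1$ is a local equation of this locus and $\varphi$ embeds the locus.

Apply Discussion~\ref{disc:facts}(\ref{fact:proj}) to $(X\times0)\cup\widetilde\psi(Z)$. Composing with the retraction gives a finite morphism $\psi\colon Z\to\Aff^n$ which is the inclusion on $Q\times0$. If $\Sigma$ is its image, then $\psi^{-1}(X)=\{t_0=0\}$, and $\psi$ maps $Z^\circ$ isomorphically onto $\Sigma\minus X$. So the conductor of $\calO(\Sigma)\subseteq\calO(Z)$ contains a positive power of $t_0$. This power is a function on $\Sigma$ with zero set $\Sigma\cap X$. By Discussion~\ref{disc:facts}(\ref{fact:glue}), a further power is the restriction of some $t\in I(X)$. Let $s\in R$ agree on $\Sigma^\circ$ with $\lambda$ times a power of $t$. Then (a), (b) and (c) hold.

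The tangent bundle of $\Sigma^\circ\cong Q^\circ\times\Aff^1$ is stably trivial, so $\calN$ is stably free. Its rank $c-1$ exceeds $\dim\Sigma=k+1$, and (d) follows from Discussion~\ref{disc:facts}(\ref{fact:bass}).
\end{proof}

\begin{notation}
For the rest of the section we fix data as in Lemma~\ref{lem:cylinder}. Using the retraction $\Sigma^\circ\to Q^\circ$, we see that every unit on $Q^\circ$ extends to a unit on $\Sigma^\circ$. As $\calN$ is free, every basis of $\calN|_{Q^\circ}$ likewise extends to a basis of $\calN$.
\end{notation}

\begin{lemma}\label{lem:normalform}
There are $y\in R$ and $f,\xi,F_1,\dots,F_{c-2}\in I(\Sigma)$ such that, with $F=f^2+y\xi$,
\begin{enumerate}
\item $y$ generates the ideal of $Q^\circ$ in $\Sigma^\circ$,
\item $F_1,\dots,F_{c-2},\xi$ form a basis of $\calN$, and
\item $V(F_1,\dots,F_{c-2},F,y)=X\cup Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
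On $\Sigma^\circ$ the $h_j$ generate the ideal $(s)$, so the functions $h_j/s$ define a morphism $\Sigma^\circ\to\PP^{c-1}$. Since $k+1\le c-3$, a general line misses its image. After a linear change of the $h_j$, the ideal $\mathfrak a=(h_1,\dots,h_{c-2})\calO(\Sigma)$ therefore equals $(s)$ on $\Sigma^\circ$. Its zero set in $\Sigma$ is $\Sigma\cap V(st)=\Sigma\cap V(h)$. For a large integer $e\ge2$, it contains $h_c^e$, $t^eh_{c-1}$ and $t^es$. So we can choose $b_j\in R$ such that
\[
y=h_c^e+t^eh_{c-1}+\sum_{j\le c-2}b_jh_j
\]
agrees with $t^es$ on $\Sigma$. This gives (a). Moreover,
\begin{equation}\label{eq:sameset}
V(y,h_1,\dots,h_{c-1})=X\cup Q,
\end{equation}
and $y,h_1,\dots,h_{c-2},h_c$ have independent differentials along $Q^\circ$.

In $R_t$ we have $I(Q)=I(\Sigma)+(y)$. Hence $h_1,\dots,h_{c-2},h_c$ are congruent modulo $y$ to elements of $I(\Sigma)R_t$, and these elements form a basis of $\calN/y\calN=\calN|_{Q^\circ}$. This basis extends to one of $\calN$. So, after adding elements of $yI(\Sigma)R_t$, we may assume that they form a basis of $\calN$. Clearing denominators, we obtain $\xi_1,\dots,\xi_{c-2},\xi\in I(\Sigma)$ which form a basis of $\calN$ and satisfy $\xi_j\equiv t^{e'}h_j\pmod{yR}$ for some $e'$.

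Each $h_j$ vanishes on $\Sigma\cap V(y)$, so there are $f_j\in I(\Sigma)$ with $f_j\equiv h_j^N\pmod{yR}$ for some $N\ge1$. Put
\[
f=f_1,\qquad F_j=f_{j+1}^2+\xi_j\quad(1\le j\le c-2).
\]
Then (b) is clear. Modulo $y$ we have $F\equiv h_1^{2N}$ and $F_j\equiv h_{j+1}^{2N}+t^{e'}h_j$, so (c) follows from~\eqref{eq:sameset}.
\end{proof}

\begin{lemma}\label{lem:twist}
Let $T$ be the subscheme of $\Aff^n$ defined by $F_1,\dots,F_{c-2}$. There are $G\in R$ and $a\in R_t$ such that
\begin{enumerate}
\item $T\cap V(F,G)=X\cup\Sigma$ as sets, and
\item in some neighborhood of $\Sigma^\circ$ in $T^\circ$, the zero set of $G-aF$ is $\Sigma^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:normalform}(b), a neighborhood of $\Sigma^\circ$ in $T^\circ$ is smooth of dimension $k+2$, and in it $\Sigma^\circ$ is the divisor of $\xi$. There we have
\[
F=\xi\eta,\qquad \eta=y+\xi\,(f/\xi)^2 .
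\]
By Lemma~\ref{lem:normalform}(a), the divisor $E$ of $\eta$ meets $\Sigma^\circ$ exactly in $Q^\circ$, and along $Q^\circ$ it is smooth and transverse to $\Sigma^\circ$.

Let $Y$ be the closure of $(T\cap V(F))\minus\Sigma$. It coincides with $E$ near $\Sigma^\circ$, so $Y\cap\Sigma\subseteq X\cup Q\subseteq V(y)$. By Discussion~\ref{disc:facts}(\ref{fact:glue}) there is $G\in I(\Sigma)$ which agrees on $Y$ with $y^N$ for some $N\ge1$. Then $T\cap V(F,G)=\Sigma\cup(Y\cap V(y))$, and Lemma~\ref{lem:normalform}(c) gives (a).

Let $\widehat\calO$ be the completion of the coordinate ring of $T^\circ$ along $\Sigma^\circ$. It has one factor for each connected component of $\Sigma^\circ$, or equivalently of $Q^\circ$. On $E$, near $Q^\circ$, the zero set of $y$ is the smooth divisor $Q^\circ$, again by Lemma~\ref{lem:normalform}(c). Hence $y=\alpha\xi^m$ in $\widehat\calO/(\eta)$, where $\alpha$ is a unit and $m$ is a positive integer on each factor. The restriction of $\alpha^N$ to $Q^\circ$ extends to a unit of $\widehat\calO/(\xi)=\calO(\Sigma^\circ)$. These two units agree modulo $(\xi,\eta)$, so they have a common lift $\beta\in\widehat\calO$, and $\beta$ is a unit. Now $G-\beta\xi^{mN}$ lies in $(\xi)\cap(\eta)=(F)$, say
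\[
G=\beta\xi^{mN}+\widehat aF .
\]
Choose $a\in R_t$ congruent to $\widehat a$ modulo $\xi^{mN}$. Since $\xi$ divides $F$, the element $G-aF$ is $\xi^{mN}$ times a unit of $\widehat\calO$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:remove}]
We may assume that the second alternative of Lemma~\ref{lem:cylinder} holds. Let $W$ be the closure in $\Aff^n$ of the set of points of $T^\circ\minus\Sigma$ at which $G-aF$ vanishes. By Lemma~\ref{lem:twist}(b), $W$ is disjoint from $\Sigma^\circ$. A zero of $F$ on $W^\circ$ would be a zero of $G$, and so would lie in $\Sigma^\circ$ by Lemma~\ref{lem:twist}(a). Thus $F$ has no zero on $W^\circ$, and $t^L=bF$ on $W$ for some $L$ and some $b\in R$.

Choose $M>L$ with $t^{M-1}a\in R$, and consider the $c$ polynomials
\[
F_1,\ \dots,\ F_{c-2},\qquad F-t^M,\qquad G-t^Ma .
\]
Their common zeros with $t=0$ form the set $(X\cup\Sigma)\cap V(t)=X$. At a common zero with $t\ne0$ we have $F=t^M\ne0$ and $G-aF=0$. Such a point lies in $W$, so it satisfies $bt^{M-L}=1$. This equation defines a closed set disjoint from $X$. Hence $X$ is open and closed in the common zero set, and Discussion~\ref{disc:facts}(\ref{fact:bor}) gives $\ara X\le c$.
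\end{proof}

\section{Moves on homotopy Cohen--Macaulay complexes}\label{sec:moves}

We now describe the combinatorial move that corresponds to the results of Section~\ref{sec:algebra}. It is in the spirit of Whitehead's expansions~\cite{Whi39} and Pachner's elementary shellings~\cite{Pac91}. It preserves the dimension, but it may change the top homology.

\begin{notation}
We write $\Ver\Gamma$ for the set of vertices of a complex $\Gamma$, $\langle\sigma\rangle$ for the complex of all subsets of $\sigma$, $\partial\sigma$ for the complex of proper subsets, and $*$ for the join. We abbreviate $\sigma\cup\{v\}$ to $\sigma\cup v$, and similarly for differences. A subcomplex $\Gamma\subseteq\Gamma'$ is \emph{induced} if it contains every face of $\Gamma'$ that is a subset of $\Ver\Gamma$. New vertices are always chosen distinct from all the vertices under discussion. We denote by $\mathcal C_k$ the class of homotopy Cohen--Macaulay complexes of dimension $k-1$.
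\end{notation}

\begin{defn}\label{defn:move}
Let $\Gamma$ be a pure complex whose facets have cardinality $k\ge1$. Let $S$ be a set of cardinality $k+1$, let $v\in S$, and let $\varnothing\ne\rho\subseteq S\minus v$. Suppose that
\[
\rho\notin\Gamma\qquad\text{and}\qquad S\minus b\in\Gamma\ \text{ for all }b\in\rho .
\]
The \emph{elementary extension} of $\Gamma$ with data $(S,v,\rho)$ is $\Gamma\cup\langle S\minus v\rangle$. An \emph{extension} is the result of finitely many elementary extensions. We write $\sim$ for the equivalence relation that they generate.
\end{defn}

In this situation a subset of $S$ belongs to $\Gamma$ exactly when it does not contain $\rho$. The new faces are the sets between $\rho$ and $S\minus v$.

\begin{thm}\label{thm:moves}
Let $k\ge1$. Every complex in $\mathcal C_k$ is equivalent under $\sim$ to a simplex.
\end{thm}

\begin{lemma}\label{lem:preserve}
Every extension of a complex in $\mathcal C_k$ lies in $\mathcal C_k$.
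\end{lemma}

\begin{proof}
Consider an elementary extension with new facet $P=S\minus v$. Only the links of subsets $\sigma\subseteq P$ are affected. If $\sigma\supseteq\rho$, its link is $\langle P\minus\sigma\rangle$. Otherwise the simplex $\langle P\minus\sigma\rangle$, of dimension $j=k-|\sigma|-1$, is attached to the old link along the faces that do not contain $\rho\minus\sigma$. These faces form either its whole boundary or a cone. In both cases the link remains $(j-1)$-connected.
\end{proof}

\begin{lemma}\label{lem:fill}
Let $k\ge1$ and $\Gamma\in\mathcal C_k$.
\begin{enumerate}
\item Let $\sigma\notin\Gamma$ be a set with $1\le|\sigma|\le k$, and let $v\notin\sigma$ be a vertex with $v*\partial\sigma\subseteq\Gamma$. There is an extension of $\Gamma$ whose new faces contained in $\Ver\Gamma\cup\sigma$ are exactly $\sigma$ and, if $|\sigma|<k$, $\sigma\cup v$.
\item Let $K\subseteq\Gamma$ be a subcomplex of dimension at most $k-2$. There is an extension of $\Gamma$ in which $\Gamma$ is induced and which contains $a*K$ for a new vertex $a$.
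\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $k$. For a given $k$, we deduce (a) from (b) for $k-1$, which is not needed when $k=1$. We then deduce (b) from (a). By Lemma~\ref{lem:preserve}, either statement can be applied repeatedly.

\underline{(a)}: If $|\sigma|=k$, use the data $(\sigma\cup v,v,\sigma)$. Suppose $|\sigma|<k$. The link $L=\lk_\Gamma v$ lies in $\mathcal C_{k-1}$ and contains $\partial\sigma$. Apply (b) to it $k-|\sigma|$ times, starting with $\partial\sigma$ and coning off the previous cone each time. This gives an extension $L'$ of $L$ in which $L$ is induced, and a set $\tau$ of $k-|\sigma|$ new vertices with $\partial\sigma*\langle\tau\rangle\subseteq L'$.

In the data $(S,u,\rho)$ of each step from $L$ to $L'$, the set $\rho$ contains a new vertex, so it is not a face of $\Gamma$. The data $(S\cup v,u,\rho)$ therefore exhibit $\Gamma\cup(v*L')$ as an extension of $\Gamma$. It has no new face contained in $\Ver\Gamma\cup\sigma$. Now choose $u\in\tau$ and perform the elementary extension with data $(\sigma\cup v\cup\tau,u,\sigma)$.

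\underline{(b)}: Since $\Gamma$ is $(k-2)$-connected, the inclusion of $K$ extends to a continuous map from the cone $K_0=a*K$ to $\Gamma$. By Zeeman's relative simplicial approximation theorem~\cite{Zee64}, there are complexes $K_0,K_1,\dots,K_r$, each obtained from the previous one by stellar subdivision at a face outside $K$, and a simplicial map $\varphi\colon K_r\to\Gamma$ which is the identity on $K$. We may assume that each subdivided face has at least two vertices. Note that $K$ is induced in every $K_i$. We shall apply (a) only to sets $\sigma\not\subseteq\Ver\Gamma$, so $\Gamma$ will remain induced throughout.

\emph{Step 1: replacing the image of a vertex.} Let $u$ be a vertex of $K_r$ outside $K$. Put $v=\varphi(u)$, and let $u'$ be a new vertex. Apply (a), with the vertex $v$, to the distinct sets
\[
\sigma=u'\cup(\varphi(\tau)\minus v),\qquad\tau\in\lk_{K_r}u,
\]
in order of increasing cardinality. This is allowed: $(\sigma\minus u')\cup v=\varphi(\tau\cup u)$ is a face, and for $b\in\sigma\minus u'$ the set $(\sigma\minus b)\cup v$ was added together with $\sigma\minus b$. Afterwards $\varphi$ is still simplicial if we redefine $\varphi(u)=u'$. Every new face that involves only $u'$ and previously existing vertices has the form $u'\cup\varphi(\tau)$, for the old map $\varphi$ and some $\tau$ with $\tau\cup u\in K_r$.

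\emph{Step 2: embedding $K_r$.} Carry out Step 1 once for each vertex of $K_r$ outside $K$. This makes $\varphi$ injective. Then carry it out a second time for each such vertex, and identify $K_r$ with its final image. We claim that the following holds for $i=r$.
\begin{equation}\label{eq:star}
\parbox{0.8\textwidth}{The current complex contains $K_i$, and each of its faces that is contained in $\Ver K_i$ but not in $\Ver K$ belongs to $K_i$.}
\end{equation}
Indeed, let $u'$ be the most recently introduced vertex of such a face, and let $u$ be the vertex whose image it replaced. The face was created in that replacement, so it is $u'\cup\varphi(\tau)$, where $\tau\cup u\in K_r$ and $\varphi$ is the map just before the replacement. The face contains no vertex of the first round. Hence $u\notin\tau$, and all vertices of $\tau$ already had their final images. So the face is the final image of $\tau\cup u$.

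\emph{Step 3: undoing the subdivisions.} Assume~\eqref{eq:star} for some $i\ge1$. Let $K_i$ arise from $K_{i-1}$ by subdividing $\rho$ with the vertex $v$. Then $\rho\notin K_i$ and $\rho\not\subseteq\Ver K$, so $\rho$ is not a face of the current complex. Apply (a), with the vertex $v$, to the sets
\[
\sigma=\rho\cup\tau,\qquad\tau\in\lk_{K_{i-1}}\rho,
\]
in order of increasing cardinality. This is allowed: $(\sigma\minus b)\cup v$ lies in $K_i$ if $b\in\rho$, and it was added together with $\sigma\minus b$ if $b\in\tau$. Since $\Ver K_{i-1}=\Ver K_i\minus v$, condition~\eqref{eq:star} now holds for $i-1$. At $i=0$ we have an extension containing $a*K$.
\end{proof}

\begin{lemma}\label{lem:complete}
Let $\Gamma\in\mathcal C_k$ and let $U$ be a finite set. Some extension of $\Gamma$ contains all subsets of $U$ of cardinality at most $k$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a minimal such subset that is not yet a face. By Lemma~\ref{lem:fill}(b), some extension contains a cone over $\partial\sigma$ but does not contain $\sigma$. By Lemma~\ref{lem:fill}(a), a further extension contains $\sigma$. Repeat.
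\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moves}]
Let $\Delta\in\mathcal C_k$. If $k=1$, then $\Delta$ is a nonempty set of points, which is an extension of one point. Let $k\ge2$, and let $\Lambda_0\in\mathcal C_{k-1}$ consist of the faces of $\Delta$ of cardinality less than $k$. By induction there is a sequence $\Lambda_0,\dots,\Lambda_m=\langle\tau\rangle$, with $|\tau|=k-1$, in which one of any two consecutive terms is an elementary extension of the other. Let $U$ be the set of all vertices of the $\Lambda_i$. Let $\Delta'$ be an extension of $\Delta$ given by Lemma~\ref{lem:complete} for this set, and let $w$ be a new vertex. We claim that
\[
\langle\tau\cup w\rangle\ \sim\ w*\Lambda_0\ \sim\ \Delta\cup(w*\Lambda_0)\ \sim\ \Delta'\cup(w*\Lambda_0)\ \sim\ \Delta'\cup(w*\Lambda_m)\ \sim\ \Delta'\ \sim\ \Delta .
\]
Let $(S,v,\rho)$ run through the data of the moves between the $\Lambda_i$. The first equivalence is given by the data $(S\cup w,v,\rho)$. For the second, add each facet $P$ of $\Delta$ with the data $(P\cup w,w,P)$. The third is given by the moves from $\Delta$ to $\Delta'$, which remain valid because every face of $w*\Lambda_0$ outside $\Delta$ contains $w$. The fourth is given by the data $(S\cup w,v,\rho\cup w)$; here we use that $S\in\Delta'$, since $S\subseteq U$ and $|S|=k$. For the fifth, choose $u\in U\minus\tau$ and extend $\Delta'$ with the data $(\tau\cup u\cup w,u,\{w\})$. The last holds by construction.
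\end{proof}

\section{Arithmetic rank from the topology of the complex}\label{sec:formula}

\begin{notation}
In this section $\Delta$ is a complex whose vertices lie in $\{1,\dots,n\}$, and $d=\dim R/I_\Delta=\dim\Delta+1$. If $i$ is not a vertex, then $x_i\in I_\Delta$.
\end{notation}

\subsection*{Coordinate subspace arrangements}

\begin{thm}\label{thm:main}
Let $k\ge1$.
\begin{enumerate}
\item If $\hdepth\Delta\ge k$ and $n\ge\max\{2k+4,\ d+k+2\}$, then $\ara I_\Delta\le n-k$.
\item If $\charact\Bbbk=0$ and $\ara I_\Delta\le n-k$, then $\hdepth\Delta\ge k$.
\end{enumerate}
\end{thm}

\begin{proof}
\underline{(a)}: Put $c=n-k$. Extend the standard basis $e_1,\dots,e_n$ of $\Bbbk^n$ to an infinite sequence $e_1,e_2,\dots$ in which any $n$ vectors are independent. For a finite set $\sigma$ of positive integers, let $E_\sigma$ be the span of the $e_i$ with $i\in\sigma$. For a complex $\Gamma$ whose vertices are positive integers, put $X_\Gamma=\bigcup_{\sigma\in\Gamma}E_\sigma$. This agrees with the earlier meaning of $X_\Delta$. Note that $E_\sigma\cap E_\tau=E_{\sigma\cap\tau}$ whenever $|\sigma\cup\tau|\le n$.

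Let $\Gamma$ be pure with facets of cardinality $k$, and let $\Gamma'$ be its elementary extension with data $(S,v,\rho)$. We claim that
\begin{equation}\label{eq:invariance}
\ara X_\Gamma\le c\quad\text{if and only if}\quad\ara X_{\Gamma'}\le c .
\end{equation}
Use the coordinates on $E_S$ given by the basis $(e_i)_{i\in S}$. Since $n\ge2k+1$, the intersection $X_\Gamma\cap E_S=\bigcup_{b\in\rho}E_{S\minus b}$ is the zero set of the product $g$ of the coordinates indexed by $\rho$. Proposition~\ref{prop:add}, with $\Sigma=E_S$ and with $s$ extending the coordinate indexed by $v$, gives the forward implication.

For the converse, apply Theorem~\ref{thm:remove} to $X=X_\Gamma$ and $P=E_{S\minus v}$. Its first hypothesis follows from Discussion~\ref{disc:facts}(\ref{fact:glue}), applied to $g$. The second holds for the vector $e_v$, because $(p,\lambda)\mapsto p+\lambda e_v$ maps $(X\cap P)\times\Aff^1$ isomorphically onto $X\cap E_S$. This proves~\eqref{eq:invariance}.

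The faces of $\Delta$ of cardinality at most $k$ form a complex $\Gamma\in\mathcal C_k$. A linear space of dimension $k$ is defined by $c$ equations, so Theorem~\ref{thm:moves} and~\eqref{eq:invariance} give $\ara X_\Gamma\le c$. Now add the remaining faces $\sigma$ of $\Delta$ in order of increasing cardinality. Each $E_\sigma$ meets the union of the previous subspaces in its coordinate hyperplanes, and $k+1\le|\sigma|\le d\le c-2$. Proposition~\ref{prop:add}, with $s=0$, applies at each step.

\underline{(b)}: The equations, and the identities showing that they generate $I_\Delta$ up to radical, involve finitely many coefficients. So we may assume that $\Bbbk=\CC$. We use Hamm's theorem~\cite{Ham71}: if a germ $(Y,0)\subseteq(\CC^N,0)$ is the zero set of $r$ holomorphic functions, then its intersection with a small sphere about $0$ is $(N-r-2)$-connected.

Let $\sigma\in\Delta$ and $L=\lk_\Delta\sigma$. Setting $x_i=1$ for $i\in\sigma$, we see that the cone $X_L\subseteq\CC^{n-|\sigma|}$ is defined by $n-k$ equations. Hence $X_L\minus\{0\}$ is $(k-|\sigma|-2)$-connected. The standard realization of $L$ is a retract of this space, by the map $x\mapsto(|x_i|)_i/\sum_j|x_j|$. So $L$ is $(k-|\sigma|-2)$-connected as well.
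\end{proof}

\begin{cor}\label{cor:formula}
Assume $n\ge2d+4$.
\begin{enumerate}
\item If $\Delta$ is homotopy Cohen--Macaulay, then $X_\Delta$ is a set-theoretic complete intersection.
\item If $\charact\Bbbk=0$, then \eqref{eq:main} and \eqref{eq:main2} hold. In particular, the converse of \textup{(a)} holds.
\end{enumerate}
\end{cor}

\begin{proof}
The case $d=0$ is trivial. Otherwise $1\le\hdepth\Delta\le d$, and Theorem~\ref{thm:main} gives (a) and~\eqref{eq:main}.

By Hochster's formula~\cite[Section~5.3]{BH93}, $\depth\FF[\Delta]\ge k$ if and only if $\widetilde H_i(\lk_\Delta\sigma;\FF)=0$ for all $\sigma\in\Delta$ and all $i\le k-|\sigma|-2$. This holds for all fields exactly when it holds with integer coefficients. By the Hurewicz theorem, $\hdepth\Delta\ge k$ is equivalent to this condition together with the simple connectivity of $\lk_\Delta\sigma$ for $|\sigma|\le k-3$. Since $\pd\FF[\Delta]=n-\depth\FF[\Delta]$, we obtain~\eqref{eq:main2}.
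\end{proof}

\begin{example}
Shellable complexes, and more generally constructible ones, are homotopy Cohen--Macaulay~\cite[Section~11]{Bjo95}. So are piecewise linear balls and spheres, and so are triangulations of the dunce hat, which are not shellable. Corollary~\ref{cor:formula}(a) applies to all of them.

On the other hand, let $\Delta$ triangulate the Poincar\'e homology sphere, with $n\ge12$ and $\Bbbk=\CC$. Then $\FF[\Delta]$ is Cohen--Macaulay of projective dimension $n-4$ for every field $\FF$. But $\hdepth\Delta=2$, so $\ara I_\Delta=n-2$.
\end{example}

\subsection*{Group presentations and computability}

\begin{thm}\label{thm:undecidable}
Let $\charact\Bbbk=0$. Consider the pairs $(n,\Delta)$ for which $d=3$ and $\FF[\Delta]$ is Cohen--Macaulay for every field $\FF$.
\begin{enumerate}
\item No algorithm decides, for such a pair, whether $X_\Delta$ is a set-theoretic complete intersection.
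\item There is no computable function $D(n)$ such that every set-theoretic complete intersection $X_\Delta$ in this class is defined by $n-3$ polynomials of degree at most $D(n)$.
\end{enumerate}
\end{thm}

\begin{proof}
By the Adian--Rabin theorem~\cite{Rab58}, no algorithm decides whether a finitely presented group $\Pi$ is trivial. Since the abelianization is computable, this remains true if we restrict to perfect groups.

From a presentation of a perfect group $\Pi$, construct a connected complex $K$ with at least one edge and with fundamental group $\Pi$. Let $K'$ have vertex set $\Ver K\times\{0,1\}$, and let its faces be the sets that project to faces of $K$. The projection is a homotopy equivalence, because its composite with the section $u\mapsto(u,0)$ is contiguous to the identity of $K'$. Let $\Delta$ be the $2$-skeleton of $K'$. It is connected, with fundamental group $\Pi$. It is pure of dimension two, because every facet of $K'$ has at least four vertices. The link of a vertex $(u,i)$ is connected, because $(u,1-i)$ is adjacent to all its other vertices.

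Since $H_1(\Delta;\mathbb Z)=0$, Hochster's formula shows that $\FF[\Delta]$ is Cohen--Macaulay for every $\FF$. Moreover, $\Delta$ is homotopy Cohen--Macaulay if and only if $\Pi$ is trivial. Take $n=\max\{10,|\Ver\Delta|\}$. By Corollary~\ref{cor:formula}, $X_\Delta$ is a set-theoretic complete intersection if and only if $\Pi$ is trivial. This proves (a).

The existence of $n-3$ polynomials of degree at most a given $D$ with zero set $X_\Delta$ is a first-order sentence about $\Bbbk$. The theory of algebraically closed fields of characteristic zero is decidable, so (b) follows from (a).
\end{proof}

\begin{remark}
The hypothesis on $n$ can always be met by adjoining variables to the ideal. For any $\Delta$, and $\charact\Bbbk=0$, Corollary~\ref{cor:formula} gives
\[
\ara\bigl(I_\Delta+(z_1,\dots,z_r)\bigr)=n+r-\hdepth\Delta\quad\text{in }R[z_1,\dots,z_r],\qquad\text{whenever }n+r\ge2d+4 .
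\]
Batavia, Pandey and Walther~\cite{BPW26} ask whether adjoining one new variable to a proper ideal of a polynomial ring always raises its arithmetic rank by one. For monomial ideals over $\Bbbk$, a positive answer is therefore equivalent to the validity of~\eqref{eq:main} for all $n$.
\end{remark}

Our proof uses the hypothesis on $n$ to realize the intermediate complexes, to embed the cylinder $\Sigma$, and to normalize the equations along it. The perturbation in the proof of Theorem~\ref{thm:remove} does not respect the grading. This leaves two problems.

\begin{question}
In characteristic zero, does $\ara I_\Delta=n-\hdepth\Delta$ hold when $n<2d+4$? When $n\ge2d+4$, can $I_\Delta$ be generated up to radical by $n-\hdepth\Delta$ homogeneous polynomials?
\end{question}

A negative answer to the second question would give a homogeneous ideal whose arithmetic rank and homogeneous arithmetic rank differ, a possibility left open in~\cite{KW10}.

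\end{document}
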